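\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\Div}{div}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\fm}{\mathfrak m}
\newcommand{\bm}{\mathbf m}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
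\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Defn}[Theorem]{Definition}

\title[Type I singularities on K\"ahler threefolds]{Finite time singularities of the Ricci flow on compact K\"ahler threefolds with at most linear volume decay are of Type I}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a finite-time singularity of the K\"ahler-Ricci flow on a compact K\"ahler threefold is of Type I if the volume decays at most linearly, and we identify the manifolds underlying its tangent flows. This range is optimal: Type II singularities occur for every faster rate on threefolds, and for every rate in higher dimensions. In all dimensions we prove the Type I bound wherever the associated contraction is locally toric, with no symmetry assumption on the metric.
\end{abstract}

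\maketitle

\section{Introduction}

\subsection{Background}

Let $(M^n,(\widetilde g_t)_{t\in[0,T)})$, $n\geq2$, be a maximal solution of
$\partial_t\widetilde\omega_t=-\Ric(\widetilde\omega_t)$
on a compact K\"ahler manifold, with $T<\infty$. The singularity is of Type I if
\begin{equation}\label{eq:TypeI}
|\Rm_{\widetilde g_t}|_{\widetilde g_t}\leq\frac{C}{T-t}
\end{equation}
on $M\times[0,T)$, and of Type II otherwise. By \cite[Theorem 1.4]{HX}, there is a surjective holomorphic map $\pi:M\to Y$ with connected fibers onto a normal K\"ahler space such that $[\widetilde\omega_0]-2\pi Tc_1(M)=\pi^*[\omega_Y]$. Thus $-K_M$ is $\pi$-ample, and
\[
\Vol_{\widetilde g_t}(M)\sim c\,(T-t)^k,\qquad k:=n-\dim Y .
\]

On surfaces every singularity is of Type I. The case $k=2$ is the flow on a del Pezzo surface, and $k=0$ is due to Conlon, Hallgren and Ma \cite{CHM}. The last case $k=1$ was settled by Cifarelli, Conlon, Hallgren and Zhang \cite{CCHZ} and by Xu and Zhang \cite{XZ2}. There the tangent flows are $\C\times\PP^1$ and the shrinker of \cite{BCCD}. These proofs use that four-dimensional tangent flows are orbifolds, together with the classification of smooth shrinkers on surfaces.

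In higher dimensions, Jian and Song \cite{JS1,JS2} proved Type I bounds for the scalar curvature and for the diameters of the fibers of $\pi$. The bound \eqref{eq:TypeI} is known under Calabi symmetry \cite{JST}, and for Fano bundles with K\"ahler-Einstein fiber \cite{JS3}. When $\pi$ is the blowup of a point, Xu and Zhang \cite{XZ1} showed that the tangent flow is the shrinker of \cite{FIK}, provided that \eqref{eq:TypeI} holds. On the other hand, \eqref{eq:TypeI} can fail on Fano manifolds \cite{LTZ}, already in dimension three \cite{MT}. Sun and Zhang \cite{SZ} conjecture that tangent flows are determined by the germs of $\pi$; see also \cite[Conjecture 1.3]{JS2}.

\subsection{Statements of main results}

Our first theorem determines all pairs $(n,k)$ for which the Type I bound always holds.

\begin{maintheorem}\label{thm:range}
\begin{enumerate}[(i)]
\item If $n=3$ and $\liminf_{t\nearrow T}(T-t)^{-1}\Vol_{\widetilde g_t}(M)>0$, then the singularity is of Type I. Every tangent flow is a smooth shrinker on one of the thirteen manifolds in Proposition \ref{prop:threefolds}, namely the one given by the germ of $\pi$ at the base point.
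\item Let $n\geq3$ and $0\leq k\leq n$, with $(n,k)\neq(3,0),(3,1)$. Then there is a flow on a projective $n$-fold which has $\Vol_{\widetilde g_t}(M)\sim c(T-t)^k$ and develops a Type II singularity.
\end{enumerate}
\end{maintheorem}

In (ii), the case $k=n$ is due to \cite{MT}. Part (i) follows from a local result which holds in every dimension.

\begin{Defn}
A \emph{model} is a smooth variety $X_0$ which is projective over $Y_0=\operatorname{Spec}\cO(X_0)$, with $-K_{X_0}$ ample, together with an action of a connected reductive group $G$ fixing a point $o\in Y_0$. We require each $G$-module $H^0(X_0,-mK_{X_0})$ to have finite multiplicities. The \emph{standard models} are:
\begin{enumerate}[(a)]
\item the toric ones, of any dimension, with $G$ the dense torus;
\item $X_{\rm dl}=\{x^2+sy^2+tz^2=0\}\subset\C^2_{s,t}\times\PP^2$, with $G=(\C^*)^2$;
\item $X_{\rm cusp}=\Bl_0\{x_1^2+x_2^2+x_3^2=w^3\}$, with $G=SO(3,\C)\times\C^*$.
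\end{enumerate}
\end{Defn}

\begin{maintheorem}\label{thm:local}
Suppose that, over a neighborhood of $y\in Y$, the map $\pi$ is biholomorphic to a standard model $X_0\to Y_0$ over a neighborhood of $o$. Then:
\begin{enumerate}[(i)]
\item The bound \eqref{eq:TypeI} holds on a neighborhood of $\pi^{-1}(y)$.
\item For $p\in\pi^{-1}(y)$ and $t_i\nearrow T$, a subsequence of $(M,(T-t_i)^{-1}\widetilde g_{t_i},p)$ converges in the smooth pointed Cheeger-Gromov sense to a complete K\"ahler-Ricci shrinker on $X_0$ with bounded curvature. The convergence is realized by holomorphic embeddings. The soliton vector field and the entropy depend only on $X_0$.
\end{enumerate}
\end{maintheorem}

\begin{Remark}
In the toric case the shrinker is torus invariant, hence unique by \cite{Cif}. For $n=2$ and $k\leq1$ all germs are toric, so Theorem \ref{thm:local} contains the main theorems of \cite{CHM,CCHZ}. In any dimension it covers blowups of submanifolds, standard flipping contractions, and bundles of toric Fano manifolds. In particular, it removes the Type I hypothesis from the result of \cite{XZ1} quoted above. For standard models it also gives the holomorphic approximation conjectured in \cite{CHL}.

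We do not prove the conjecture of \cite{SZ} for general germs. Nor do we prove uniqueness of the shrinker metrics on $X_{\rm dl}$ and $X_{\rm cusp}$; uniqueness of smooth shrinkers is treated in \cite{EZ}.
\end{Remark}

\subsection{Outline of the paper}

In \S\ref{sec:prelim} we state the results we use from Bamler's theory and from the preprints \cite{JS1,JS2,HZ}. In \S\ref{sec:shrinkers} we extend the reductivity and volume minimization theorems of Tian and Zhu \cite{TZ} to singular limit shrinkers. For smooth noncompact shrinkers see \cite{SZ,EZ}.

In \S\ref{sec:filtration} we filter the local anticanonical ring of $\pi$ by rate of decay along the flow. This adapts the two-step degeneration of Donaldson and Sun \cite{DS} and of Chen, Sun and Wang \cite{CSW}. We show that the symmetries of the germ, which need not preserve the metric or extend to $M$, pass to the tangent flow. The equivariant viewpoint goes back to \cite{DaS}. In \S\ref{sec:identify} we deduce that the tangent flow of a standard model is the model itself.

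In \S\ref{sec:threefolds} we list the threefold germs. In \S\ref{sec:TypeII} we construct the Type II examples, two of them by a barycenter obstruction in the spirit of \cite{Del,LTZ}. Smoothness of tangent flows does not by itself give \eqref{eq:TypeI}, and the entropy gap used in \cite{CCHZ} is not available here. In \S\ref{sec:proofs} we replace it by an induction over the strata of the model.

\section{Preliminaries and notation}\label{sec:prelim}

\subsection{Pointed flows}

We write $\Delta=\operatorname{tr}_\omega\ddb$, $R=\operatorname{tr}_\omega\Ric$ and $dV=\omega^n/n!$. We may assume $T\geq2$. Put
\[
g_\tau:=\tau^{-1}\widetilde g_{T-\tau},\qquad 0<\tau\leq1 .
\]
Parabolic rescaling is then the substitution $\tau\mapsto c\tau$. Given $p\in M$, let $\mu_\tau=(2\pi)^{-n}e^{-f_\tau}dV_{g_\tau}$ be a limit of the conjugate heat kernel measures based at $(p,t_j)$, with $t_j\nearrow T$. The Nash entropy $\cN(\tau)=\int f_\tau\,d\mu_\tau-n$ is bounded and nonincreasing. Let $\cN(0)$ be its limit at $0$. We write $\dist_\tau$ for the distance of $g_\tau$, and $B_\tau(r)$ for the $g_\tau$-ball of radius $r$ about $p$.

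\begin{Proposition}\label{prop:basic}
We have $\pi^*\omega_Y\leq C\widetilde\omega_t$. Moreover, for $0<\sigma\leq\tau\leq1$ and uniformly in $p$:
\begin{enumerate}[(i)]
\item $|R_{g_\tau}|\leq C$;
\item $\|\phi\|_{L^{2n/(n-1)}}\leq C\|\phi\|_{W^{1,2}}$ with respect to $g_\tau$;
\item $\dist_\tau\leq\sqrt{\sigma/\tau}\,\dist_\sigma+C_1$;
\item $C^{-1}\dist_\tau(p,\cdot)^2-C\leq f_\tau\leq C\dist_\tau(p,\cdot)^2+C$, and $\int f_\tau^2\,d\mu_\tau\leq C$.
\end{enumerate}
\end{Proposition}

\begin{proof}
The first assertion and (i) are \cite[Proposition 2.1, Theorem 1.1]{JS1}. Then (ii) follows from \cite{Ye}. By \cite[Lemma 4.1]{JS2}, the conjugate heat kernel measures satisfy $\int d_{\widetilde g_s}(x,\cdot)^2\,d\nu_{x,t;s}\leq C(t-s)$. With the monotonicity of the $W_1$-distance \cite[Lemma 2.7]{Bam1}, this gives (iii). With \cite[Theorem 7.2]{Bam1}, it gives the lower bound in (iv). For the upper bound, integrate the Gaussian lower bound of \cite[Theorem 1.4]{BZ}, between the times $T-\tau$ and $T-\tau/2$, against $\mu_{\tau/2}$. The $L^2$ bound is in \cite[\S5]{Bam1}.
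\end{proof}

Let $\mathcal F$ be the class of pointed flows $\cM=(g_\tau,p,\mu_\tau)_{\tau\in(0,1]}$ consisting of the rescalings of the flows above and their complete smooth Cheeger-Gromov limits. All members satisfy (i)--(iv). By (iv), $\cN(\tau)$ is continuous under such limits.

\subsection{Limit shrinkers}

The next theorem combines \cite{Bam2,Bam3} with \cite[Theorems A, B, C]{HZ}. It extends from compact flows to $\mathcal F$ by a diagonal argument.

\begin{Theorem}\label{thm:compact}
Let $\cM_i\in\mathcal F$ and $\tau_i\to0$ satisfy $\cN_i(c\tau_i)-\cN_i(\tau_i)\to0$ for all $c>0$. After passing to a subsequence, there is a singular shrinker $(X,\omega,f)$ with the following properties.
\begin{enumerate}[(i)]
\item On the regular part $X^\reg$,
\[
\Ric+\ddb f=\omega,\qquad R+|\partial f|^2=f-W,\qquad R\geq0,
\]
where $W=\lim\cN_i(\tau_i)$. The function $f$ is proper on $X$, and $\nu=(2\pi)^{-n}e^{-f}dV$ is a probability measure on $X^\reg$. The singular set has Minkowski codimension at least four.
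\item $X$ is a simply connected normal klt variety with smooth locus $X^\reg$, and $\omega$ has locally bounded potentials. It is projective over $\operatorname{Spec}\cO(X)$, and $-K_X$ is ample.
\item The field $Z=\nabla^{1,0}f$ is holomorphic. Its imaginary part generates a compact torus $\mathbb T_Z$ of isometries, whose complexification acts algebraically. The nonconstant homogeneous regular functions have positive $Z$-weight.
\item Let $\phi_\tau$ be the flow of $\operatorname{Re}Z$ for time $-\log\tau$. There are open embeddings $\psi_i$ of an exhaustion of $X^\reg$ under which $g_{i,\tau\tau_i}\to\phi_\tau^*g$, $f_{i,\tau\tau_i}\to\phi_\tau^*f$ and $J_i\to J$, locally smoothly on $X^\reg\times(0,\infty)$.
\end{enumerate}
\end{Theorem}

We call such an $X$ a \emph{limit shrinker}. Tangent flows arise when $\cM_i$ is constant. The bound on $R$ and the Sobolev inequality pass to $X^\reg$. The anticanonical ring
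\[
A(X)=\bigoplus_{m\geq0}A_m(X)=\bigoplus_{m,a}A_{m,a}(X),\qquad A_m(X)=H^0(X,-mK_X),
\]
is a finitely generated normal domain. Here $a$ is the eigenvalue of the Lie derivative $L_Z$, and $\bigoplus_{b\leq a}A_{m,b}(X)$ is finite dimensional. A holomorphic tensor on $X^\reg$ is \emph{homogeneous} if it is an eigenvector of $L_Z$. By normality and GAGA, homogeneous sections of $-mK$ belong to $A_m(X)$.

\begin{Lemma}\label{lem:gauge}
Let $\varphi_i$ be real functions on the domains of $\psi_i$ such that $\partial\bar\partial\varphi_i\to0$ with respect to $\psi_i^*J_i$. Then there are complex functions $h_i$, defined on an exhaustion, with $2\operatorname{Re}h_i=\varphi_i$ and $\bar\partial h_i\to0$. All convergence is locally smooth.
\end{Lemma}

\begin{proof}
Regional fundamental groups of klt singularities are finite \cite{Br}, so $H^1(X^\reg,\R)=H^1(X,\R)=0$. Since $X^\reg$ is quasi-projective, it is exhausted by compact domains which are deformation retracts. On each of them $d^c\varphi_i$ has small differential, so it is exact up to a small error. A suitable multiple of the primitive is $\operatorname{Im}h_i$.
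\end{proof}

\section{Holomorphic tensors on limit shrinkers}\label{sec:shrinkers}

Fix a limit shrinker $X$. Put $\Delta_f=\Delta-\operatorname{Re}Z$ and $\Div_fV=\nabla_iV^i-V(f)$.

\subsection{Growth estimates}

A function on $X^\reg$ is \emph{tempered} if it is bounded by a polynomial in $f$. It is \emph{$L^p$-tempered} if its $L^p(dV)$ norm on $\{f\leq r\}$ grows polynomially in $r$. The letter $P$ denotes tempered functions. The Minkowski bound gives cutoff functions $\chi_j$, vanishing near the singular set, with $\nabla\chi_j\to0$ in $L^q_{\rm loc}$ for all $q<4$. So we may integrate tempered quantities by parts against $\nu$.

\begin{Lemma}\label{lem:moser}
Suppose $\phi\geq0$ is continuous, $\Delta_f\phi\geq-P\phi$ weakly on $X^\reg$, and $\phi$ is $L^p$-tempered for some $p>2$. Then $\phi$ is tempered and $|\nabla\phi|$ is $L^2$-tempered.
\end{Lemma}

\begin{proof}
Fix $\beta>0$ with $2(1+\beta)<p$. By H\"older's inequality, $\int|\nabla\chi_j|^2\phi^{1+\beta}\to0$ on bounded sets. We may therefore test the inequality against $\zeta^2\phi^\beta\min(\phi,l)^\gamma$, where $\zeta$ is a cutoff on a unit ball, as if there were no singular set. Run Moser iteration, letting $l\to\infty$ at each step. This bounds $\phi$, with constants polynomial in $P$ and $|\nabla f|$. The gradient bound is Caccioppoli's inequality.
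\end{proof}

For a homogeneous holomorphic tensor $s$, the Bochner formula gives
\begin{equation}\label{eq:bochner}
\Delta_f|s|^2=|\nabla s|^2-c|s|^2,\qquad\Delta_f\log|s|^2\geq-c,
\end{equation}
with $c$ constant. Hence Lemma \ref{lem:moser} applies to any positive power of $|s|$ which satisfies its integrability hypothesis.

\begin{Lemma}\label{lem:growth}
Let $0\neq\sigma\in A_{m,a}(X)$. Then $a\geq-nm$, $|\sigma|$ is tempered, and $|\sigma|^{-\epsilon}$ is $L^1$-tempered for small $\epsilon>0$. Homogeneous holomorphic vector fields on $X^\reg$ are tempered.
\end{Lemma}

\begin{proof}
The metric $h=e^{-f}\det g$ on $-K$ has curvature $\omega$, so its local weights are bounded. Hence $|\sigma|$ is locally bounded on $X$, and $|\sigma|^{-\epsilon}$ is locally integrable because $X$ is klt. Along the flow of $\operatorname{Re}Z$, the derivatives of $\log|\sigma|^2$, $\log dV$ and $f$ are
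\[
a+m(n-R),\qquad n-R,\qquad f-W-R .
\]
Since $R$ is bounded, the growth statements follow. Backward flow lines stay in a compact subset of $X$. If $a+mn<0$, then $|\sigma|$ would be unbounded along them.

Now choose homogeneous $\sigma_0,\dots,\sigma_n\in A_m(X)$ whose ratios $\sigma_j/\sigma_0$ are algebraically independent. The homogeneous tensors $\beta_j=\sigma_0\nabla\sigma_j-\sigma_j\nabla\sigma_0$ are $L^2$-tempered by \eqref{eq:bochner}. They are tempered by Lemma \ref{lem:moser} applied to $|\beta_j|^{1/2}$. For a homogeneous field $V$, both $\beta_j(V)$ and $D=\beta_1\wedge\dots\wedge\beta_n\neq0$ lie in $A(X)$. Cramer's rule gives $|V|\leq P/|D|$. Apply Lemma \ref{lem:moser} to a small power of $|V|$.
\end{proof}

\subsection{Vector fields}

The use of a refined Kato inequality in the next proof is borrowed from \cite{HZ}.

\begin{Lemma}\label{lem:fields}
Let $V\neq0$ be a holomorphic vector field on $X^\reg$ with $[Z,V]=\kappa V$ and $\kappa\leq0$. Set $u=u_V:=-\Div_fV$. Then $V=\nabla^{1,0}u$, and $u$ and $|\nabla u|$ are tempered.
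\begin{enumerate}[(i)]
\item If $\kappa=0$, then $V'=\nabla^{1,0}\bar u$ is holomorphic, commutes with $Z$, and has $u_{V'}=\bar u$.
\item If $\kappa<0$, then $\kappa=-1$, $\bar u\in A_{0,1}(X)$, and $V\bar u$ is a nonzero constant.
\end{enumerate}
\end{Lemma}

\begin{proof}
The soliton equation gives $V=\nabla^{1,0}u$, so $\Delta u-\bar Zu=-u$. Also $u_Z=f-W-n$. Taking the weighted divergence of $[Z,V]=\kappa V$ gives $(Z-\bar Z)u=\kappa u$. Therefore
\begin{equation}\label{eq:eigen}
\Delta_fu=-(1+\tfrac\kappa2)u,\qquad\Div_fV'=-(1+\kappa)\bar u,\qquad\text{where }V'=\nabla^{1,0}\bar u .
\end{equation}
By \eqref{eq:bochner}, $|\nabla V|$ is $L^2$-tempered, and hence so is $u$. Let $Q=1+|u|^2$. Since $|\bar\partial u|=|V|$,
\[
\Delta_f\log Q\geq-C+Q^{-2}\big(|\partial u|^2-2|u|^2|\partial u||V|\big)\geq-C-|V|^2 .
\]
Lemma \ref{lem:moser} applied to $Q^{1/4}$ shows that $u$ is tempered. Then $|\nabla u|$ is $L^2$-tempered by Caccioppoli's inequality.

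Let $w$ be the real or imaginary part of $u$, and put $q=(1+|\nabla w|^2)^{1/2}$. Then $|\Delta w|\leq Pq$. The Bochner formula and the refined Kato inequality
$|\nabla^2w|^2\geq(1+\epsilon_n)|\nabla|\nabla w||^2-C(\Delta w)^2$
give $\Delta_fq^{1-\epsilon_n}\geq-Pq^{1-\epsilon_n}$. By Lemma \ref{lem:moser}, $q$ is tempered.

We may now integrate the Bochner formula for $\bar u$. With \eqref{eq:eigen} it reads
\[
\int|\bar\partial V'|^2\,d\nu=\kappa\int|V'|^2\,d\nu .
\]
This proves (i). If $\kappa<0$, then $V'=0$. So $\bar u$ is holomorphic, and $\kappa=-1$ by \eqref{eq:eigen}. Finally, $V\bar u=|V|^2$ is holomorphic and real, hence constant.
\end{proof}

Equip $A_m(X)$ with the inner product $\int\langle s,s'\rangle_{h^m}\,d\nu$. If $V$ commutes with $Z$, then $L_V=\nabla^h_V+mu_V$ on $A_m(X)$. Integration by parts gives
\begin{equation}\label{eq:toeplitz}
\langle L_Vs,s'\rangle=(m+1)\int u_V\langle s,s'\rangle_{h^m}\,d\nu .
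\end{equation}
Let $H$ be the group of automorphisms of the bigraded algebra $A(X)$, and $\mathfrak h$ its Lie algebra.

\begin{Corollary}\label{cor:reductive}
The algebra $\mathfrak h$ is closed under adjoints. Every compact connected subgroup of $H$ is conjugate to one acting on $X$ by isometries preserving $f$.
\end{Corollary}

\begin{proof}
An element of $\mathfrak h$ induces a vector field $V$ commuting with $Z$. On $A_m(X)$ it equals $L_V+mc$, where $c$ is a holomorphic function of weight zero, hence a constant. By \eqref{eq:toeplitz} its adjoint is $L_{V'}+m\bar c$. So the skew-adjoint elements generate a maximal compact subgroup of the identity component of $H$. They are $\sqrt{-1}$ times the elements with $u_V$ and $c$ real. For these, $\operatorname{Im}V$ is a Killing field preserving $f$.
\end{proof}

\subsection{The distribution of weights}

Let $\mathbb T\supset\mathbb T_Z$ be a compact torus of holomorphic isometries preserving $f$. We identify its Lie algebra $\mathfrak t$ with a space of fields $V$ having real potentials $u_V$. These define a moment map $u:X^\reg\to\mathfrak t^*$. Let $A_m(X)_\alpha$ be the weight spaces.

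\begin{Proposition}\label{prop:DH}
As $m\to\infty$, the measures $m^{-n}\sum_\alpha\dim A_m(X)_\alpha\,\delta_{\alpha/m}$ converge vaguely to $(2\pi)^{-n}u_*dV$. Moreover, $\int u\,d\nu=0$.
\end{Proposition}

\begin{proof}
The last assertion is \eqref{eq:toeplitz} with $m=0$. Let $\rho_{m,\alpha}=\sum_j|s_j|^2_{h^m}\,d\nu/dV$ for an orthonormal basis of $A_m(X)_\alpha$, and let $\rho_m=\sum_\alpha\rho_{m,\alpha}$. Moser iteration gives $\rho_m\leq Cm^n$.

The quasi-projective manifold $X^\reg$ has a complete K\"ahler metric, so H\"ormander's estimate holds on it \cite{Dem}. Also $A_m(X)$ is dense in the space of $L^2$ holomorphic sections, by Fourier expansion. Tian's peak section argument \cite{Tian} therefore applies at each $x\in X^\reg$. It shows that $m^{-n}\rho_m(x)\to(2\pi)^{-n}$, and that the unit reproducing kernel $s_x$ converges to the Gaussian at scale $m^{-1/2}$.

The probability measure $\sum_\alpha(\rho_{m,\alpha}/\rho_m)(x)\,\delta_{\alpha/m}$ has Fourier transform $V\mapsto\langle e^{\sqrt{-1}L_V/m}s_x,s_x\rangle$. The isometry $e^{\sqrt{-1}L_V/m}$ moves $x$ by $O(1/m)$, and $L_V=\nabla_V^h+mu_V$. So the transform tends to $e^{\sqrt{-1}u_V(x)}$, and the measures converge to $\delta_{u(x)}$.

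If $\alpha/m$ lies in a fixed compact set, then \eqref{eq:toeplitz} with $V=Z$ shows that a unit section of weight $\alpha$ has mass at most $\epsilon$ outside $\{f\leq C/\epsilon\}$. In particular, these weight spaces have total dimension $O(m^n)$. The result follows by dominated convergence.
\end{proof}

\begin{Corollary}\label{cor:countable}
The field $Z\in\mathfrak t$ and the entropy $W$ are determined by the graded $\mathbb T$-character of $A(X)$. The set $\Sigma\subset\R$ of all weights $a$ occurring on limit shrinkers is countable.
\end{Corollary}

\begin{proof}
By Jensen's inequality and $\int u\,d\nu=0$, the function $V\mapsto\int e^{-u_V}dV$ on $\mathfrak t$ has a unique minimum. It is attained at $Z$ and equals $(2\pi)^ne^{W+n}$. This function depends only on the character. A finitely generated multigraded algebra has the Hilbert function of a monomial algebra, so there are only countably many characters.
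\end{proof}

\section{The filtration defined by the flow}\label{sec:filtration}

\subsection{Decay rates}

A \emph{marked flow} is a member of $\mathcal F$ with the following data: a connected open set $\cV$ containing $\overline B_\tau(C_1+2)$ for some $\tau$, a proper holomorphic map $\pi$ from $\cV$ to a Stein space, and functions $v_\tau$ on $\cV$ with
\[
\ddb v_\tau=\tau(\omega_\tau-\Ric(\omega_\tau)),\qquad\partial_\tau v_\tau=R_{g_\tau}.
\]
The first equation is preserved by the second, so it need only be solved at one time. By Proposition \ref{prop:basic}(iii), for each $r$ the balls $B_\tau(r)$ lie in a fixed compact subset of $\cV$ once $\tau$ is small.

The flow on $M$ is marked by the preimage of any small Stein neighborhood of $\pi(p)$, because $\pi^*\omega_Y\leq C\widetilde\omega_t$. The flow of a smooth limit shrinker $X$, with any base point, is marked by $\cV=X$ and
\begin{equation}\label{eq:vX}
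v_\tau=\tau\phi_\tau^*f+(1-\tau)W .
\end{equation}

Let $\cA_m=H^0(\cV,-mK)$. For $s\in\cA_m$ and $\gamma\geq0$, put
\[
|s|^2_{\tau,\gamma}=|s|^2_{g_\tau}e^{-\gamma v_\tau},\qquad N^\gamma_\tau(s)=\int(L-f_\tau)_+|s|^2_{\tau,\gamma}\,d\mu_\tau,\qquad N_\tau=N^0_\tau .
\]
Here $L$ is fixed so large that $L>\sup|R|$, and that $\{f_\tau\leq L-1\}$ contains $B_\tau(C_1+2)$ and has $\mu_\tau$-measure at least $\frac12$. The twist $\gamma$ will let us use H\"ormander's estimate without any bound on $v$.

If $\gamma\tau\leq m+1$, the scalar curvature bound gives
\[
\Delta\log|s|^2_{\tau,\gamma}\geq-C_m,\qquad\big|\tau\partial_\tau\log|s|^2_{\tau,\gamma}\big|\leq C_m .
\]
Moser iteration and Proposition \ref{prop:basic}(iii) then yield
\begin{equation}\label{eq:MV}
\sup_{B_\sigma(\sqrt{\tau/\sigma})}|s|^2_{\sigma,\gamma}\leq C(\tau/\sigma)^CN_\tau^\gamma(s),\qquad\sigma\leq\tau .
\end{equation}
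Fix $\theta\in(0,1)$ such that $\{f_\sigma\leq L\}\subset B_\sigma(\theta^{-1/2})$ for all $\sigma$.

Suppose that marked flows converge as in Theorem \ref{thm:compact}, that $\cV_i\supset B_{\tau_i}(r_i)$ with $r_i\to\infty$, and that $N_{\tau_i}(s_i)\leq C$. A subsequence of $\psi_i^*s_i$ converges on $\{f<L\}\cap X^\reg$ to a holomorphic section $\sigma$. Since $\nu$ has full mass on $X^\reg$, Fatou's lemma and \eqref{eq:MV} give
\begin{equation}\label{eq:normconv}
N_1(\sigma)\leq\liminf N_{\tau_i}(s_i),\qquad N_\tau(\sigma)=\lim N_{\tau\tau_i}(s_i)\quad\text{for }\tau\leq\theta .
\end{equation}
The same holds for $N^{\gamma_i}$ when $\gamma_i\tau_i\to0$. In that case we replace $s_i$ by $e^{-h_i}s_i$, where $h_i$ is given by Lemma \ref{lem:gauge} for $\varphi_i=\gamma_iv_{\tau_i}$.

Expand $\sigma$ in a Fourier series for $\mathbb T_Z$. Each term extends along the flow of $Z$ to an element $\sigma_b\in A_{m,b}(X)$, and
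\begin{equation}\label{eq:fourier}
N_\tau(\sigma)=\sum_b\tau^bN_1(\sigma_b).
\end{equation}

Call $\tau$ \emph{$\delta$-small} if, for some $\tau'\in[\tau/\delta,1]$, we have $\cN(0)-\cN(\tau')\leq\delta$ and $\overline B_{\tau'}(C_1+2)\subset\cV$.

\begin{Lemma}\label{lem:annulus}
Given $m$ and $a\notin\Sigma$, there is $\delta>0$ with the following property. For any marked flow, any $0\neq s\in\cA_m$, any $\delta$-small $\tau$ and any $\gamma\leq\delta/\tau$,
\[
N^\gamma_{\theta\tau}(s)\geq\theta^aN^\gamma_\tau(s)\quad\Longrightarrow\quad N^\gamma_{\theta^2\tau}(s)>\theta^aN^\gamma_{\theta\tau}(s).
\]
\end{Lemma}

\begin{proof}
Take counterexamples with $\delta\to0$, normalized by $N^\gamma_{\theta\tau}(s)=1$. Their limit $\sigma$ satisfies $N_\theta(\sigma)=1$, $N_1(\sigma)\leq\theta^{-a}$ and $N_{\theta^2}(\sigma)\leq\theta^a$. By \eqref{eq:fourier},
\[
\sum_b\theta^bN_1(\sigma_b)\,(\theta^{a-b}+\theta^{b-a}-2)\leq0 .
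\]
This is impossible because $a\notin\Sigma$.
\end{proof}

Since $\Sigma$ is countable, Lemma \ref{lem:annulus} and \eqref{eq:MV} show that the limit
\[
d(s):=\lim_{\tau\to0}\frac{\log N_\tau(s)}{\log\tau}\in(-\infty,\infty]
\]
exists. It is unchanged if $N$ is replaced by $N^\gamma$, because $v_\tau$ stays bounded on compact sets. It satisfies $d(s+s')\geq\min(d(s),d(s'))$ and, by \eqref{eq:MV}, $d(ss')\geq d(s)+d(s')$.

If $s\neq0$, then $d(s)<\infty$. Indeed, $|s|_{g_\tau}\geq\tau^C|s|_{g_1}$ and $\mu_\tau\leq C\tau^{-C}dV_{g_1}$, while some negative power of $|s|_{g_1}$ is locally integrable. So $|s|_{g_\tau}\geq\tau^{C'}$ on a subset of $\{f_\tau\leq L-1\}$ of measure at least $\frac14$.

\begin{Defn}
Marked flows $\cM_i$ and scales $\tau_i\to0$ form an \emph{admissible sequence} if:
\begin{enumerate}[(a)]
\item the $\cM_i$ share the set $\cV$, the map $\pi$ and the point $\pi(p)$;
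\item they converge smoothly, by maps which are the identity on $\cV$, to a marked flow $\cM_\infty$;
\item all $\cM_i$ and $\cM_\infty$ have the same function $d$ and the same value $\cN(0)$.
\end{enumerate}
\end{Defn}

A constant sequence is admissible for any $\tau_i\to0$. For an admissible sequence, every sufficiently small $\tau$ is $\delta$-small for all large $i$. So Theorem \ref{thm:compact} applies, and we let $X$ denote the limit along a subsequence.

\begin{Lemma}\label{lem:limits}
Let $U\subset\cA_m$ be finite dimensional, and let $s_i\in U$ satisfy $N_{\tau_i}(s_i)=1$. A subsequence converges on $X^\reg$ to some $\sigma\in A_m(X)$ with $N_1(\sigma)=1$. If $d\leq a$ on $U\setminus0$, then $\sigma$ has only weights $\leq a$. If $d\geq a$ on $U$, then $\sigma$ has only weights $\geq a$.
\end{Lemma}

\begin{proof}
Suppose $d<a'$ on $U\setminus0$, with $a'\notin\Sigma$. We claim that there is $\tau_0$ such that
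\begin{equation}\label{eq:uniform}
N_{\theta\tau}(s)>\theta^{a'}N_\tau(s)\qquad\text{for }s\in U\setminus0,\ \tau\leq\tau_0,\ i\text{ large}.
\end{equation}
On $\cM_\infty$, for each $s$ and $\tau$ the inequality holds at $\theta^j\tau$ for some large $j$. It is an open condition, and it persists as $j$ increases. So the claim for $\cM_\infty$ follows by compactness. It passes to $\cM_i$ for $\tau\in[\theta\tau_0,\tau_0]$ by convergence, and then to smaller $\tau$ by Lemma \ref{lem:annulus}.

Thus $N_{\theta^{-j}\tau_i}(s_i)\leq\theta^{-ja'}$ for each $j$. The limit therefore exists on all of $X^\reg$, and it has weights $\leq a'$ by \eqref{eq:normconv} and \eqref{eq:fourier}. If instead $d>a''$ on $U$, with $a''\notin\Sigma$, then Lemma \ref{lem:annulus} forces $N_{\theta\tau}(s)\leq\theta^{a''}N_\tau(s)$ for all $\delta$-small $\tau$. Hence $\sigma$ has weights $\geq a''$.
\end{proof}

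\begin{Lemma}\label{lem:positive}
If $h\in\cA_0$ vanishes at $p$, then $d(h)>0$. Consequently, for each $r$, the balls $B_\tau(r)$ eventually lie in any given neighborhood of the fiber through $p$.
\end{Lemma}

\begin{proof}
Clearly $d(h)\geq0$. If $d(h)=0$, then suitable multiples $h_i$ of $h$ converge to a constant $c\neq0$. Then $N_{\tau_i}(h_i-c)\to0$, and \eqref{eq:MV} gives $h_i(p)\to c$, a contradiction. For the last statement, apply \eqref{eq:MV} to functions cutting out the fiber.
\end{proof}

In particular, we may always shrink $\cV$ to the preimage of a smaller Stein neighborhood of $\pi(p)$.

\subsection{The graded ring}

Let $\gr_a\cA_m=\{d\geq a\}/\{d>a\}$. Choose subspaces $U_{m,a}\subset\cA_m$ which map isomorphically onto $\gr_a\cA_m$.

\begin{Proposition}\label{prop:graded}
For an admissible sequence, $d$ takes a discrete set of values on each $\cA_m$. Along a subsequence there are isomorphisms $\iota_i:A_{m,a}(X)\to U_{m,a}$ with $\psi_i^*\iota_i\sigma\to\sigma$. The multiplication $\bm_i$ of $\gr\cA$, transported by $\iota_i$, converges in each bidegree to the multiplication $\bm$ of $A(X)$.
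\end{Proposition}

\begin{proof}
Let $E=\bigoplus_{b\leq a}A_{m,b}(X)$. Applying Lemma \ref{lem:limits} to orthonormal bases gives
\begin{equation}\label{eq:dim}
\dim\cA_m/\{d>a\}\leq\dim E .
\end{equation}
In particular, the values of $d$ are discrete. We claim that equality holds.

Put $\gamma_i=(m+1)/\tau_i$. Apply Lemma \ref{lem:gauge} to $\varphi_i=\gamma_iv_{\tau_i}-(m+1)f$. For $\sigma\in E$, consider the smooth sections $\chi_ie^{h_i}\sigma$, where the cutoffs $\chi_i$ exhaust $X^\reg$ slowly. By Lemma \ref{lem:growth}, their $\bar\partial$ tends to zero in $L^2$ for the norm $|\cdot|_{\tau_i,\gamma_i}$. The curvature of this norm plus $\Ric(\omega_{\tau_i})$ equals $(m+1)\omega_{\tau_i}$, and $\cV$ is weakly pseudoconvex. So H\"ormander's estimate \cite{Dem} gives linear maps $\sigma\mapsto s_i\in\cA_m$, uniformly bounded in this $L^2$ norm, with $e^{-h_i}\psi_i^*s_i\to\sigma$.

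As in \eqref{eq:normconv}, $N^{\gamma_i}_{\tau\tau_i}(s_i)\to N^{m+1}_\tau(\sigma)$ for $\tau\leq\theta$, where the right side is defined using \eqref{eq:vX}. As $\tau\to0$, the function \eqref{eq:vX} tends uniformly to $W$ on $\{\phi_\tau^*f<L\}$. Let $a'>a$ with $a'\notin\Sigma$. By \eqref{eq:fourier}, for a small fixed $\tau$ and all large $i$,
\[
N^{\gamma_i}_{\theta\tau\tau_i}(s_i)>\theta^{a'}N^{\gamma_i}_{\tau\tau_i}(s_i)\qquad\text{for all }\sigma\in E\setminus0 .
\]
We may assume $(m+1)\tau\leq\delta$. Then Lemma \ref{lem:annulus} gives $d(s_i)\leq a'$. So $E$ injects into $\cA_m/\{d>a'\}$, and letting $a'\searrow a$ proves the claim.

By Lemma \ref{lem:limits} and equality in \eqref{eq:dim}, orthonormal bases of $U_{m,a}$ subconverge to a basis of $A_{m,a}(X)$. This defines $\iota_i$. For $\sigma,\sigma'$ of weights $a,a'$, write
\[
\iota_i\sigma\cdot\iota_i\sigma'=\iota_i\bm_i(\sigma,\sigma')+r_i .
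\]
Here $r_i$ lies in a fixed finite dimensional space on which $d>a+a'$. Normalized limits of the two terms on the right have different weights, so they cannot cancel. Hence both terms are bounded, $r_i\to0$, and $\bm_i(\sigma,\sigma')\to\sigma\sigma'$.
\end{proof}

\subsection{Symmetries}

Now suppose that $\cV$ is the preimage in a model $X_0$ of a Stein neighborhood of $o=\pi(p)$. Let $A=A(X_0)\subset\cA$, and let $\fm\subset A_0$ be the ideal of $o$. By GAGA, $\cA_m=A_m+\fm^j\cA_m$ for every $j$. Lemma \ref{lem:positive} then shows that $\gr A=\gr\cA$, and that $d$ is determined by its restriction to $A$. We take $U_{m,a}\subset A_m$.

\begin{Lemma}\label{lem:invariant}
The subspaces $\{d\geq a\}\subset A_m$ are $G$-invariant.
\end{Lemma}

\begin{proof}
Since $G$ is connected, it suffices to show $d(L_Vs)\geq d(s)$ for $V\in\operatorname{Lie}G$. Suppose this fails for some $s$. We may assume $s\in U_{m,d(s)}$. Use a constant admissible sequence. Choose a finite set $I$ of bidegrees containing $(0,1)$, the bidegree of $s$, and those of a set of generators of $A(X)$. Let
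\[
\kappa=\min\{d(L_Vs')-a:\ s'\in U_{m,a},\ (m,a)\in I\}<0 .
\]
Let $c_i$ be the largest operator norm of $L_V$ on these spaces, with respect to $N_{\tau_i}^{1/2}$. Then $c_i^2\geq\tau_i^{\kappa+o(1)}$.

For $\sigma\in A_{m,a}(X)$ with $(m,a)\in I$, write $L_V\iota_i\sigma=s_i'+s_i''$, where $s_i'\in U_{m,a+\kappa}$ and $d(s_i'')>a+\kappa$. By \eqref{eq:uniform} and the discreteness of $d$, we have $N_{\tau_i}(s_i'')\leq\tau_i^{\kappa+\epsilon}$ for some $\epsilon>0$. Hence $c_i^{-1}L_V\iota_i\sigma$ subconverges to an element of $A_{m,a+\kappa}(X)$, and these limits are not all zero.

Ratios of monomials in the generators give local coordinates on $X^\reg$. So $c_i^{-1}\psi_i^*V$ converges to a holomorphic field $V_\infty\neq0$ with $[Z,V_\infty]=\kappa V_\infty$. By Lemma \ref{lem:fields}, $\kappa=-1$ and $V_\infty h$ is a nonzero constant for some $h\in A_{0,1}(X)$. But $\iota_ih\in\fm$ and $V(\fm)\subset\fm$. By Lemma \ref{lem:positive}, $s_i'=0$ for $\sigma=h$, a contradiction.
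\end{proof}

Thus $G$ acts on $\gr A$. By complete reducibility, $\gr A_m\cong A_m$ as $G$-modules.

\begin{Proposition}\label{prop:equivariant}
For an admissible sequence, there is a homomorphism $G\to H$ such that $A_{m,a}(X)\cong\gr_aA_m$ as $G$-modules for all $m,a$.
\end{Proposition}

\begin{proof}
The degree $a+(n+1)m$ is positive except on constants, by Lemma \ref{lem:growth}. Truncate both algebras above a degree $N$ which exceeds the degrees of a set of generators and relations of $A(X)$. Then $\bm_i\to\bm$ in the finite dimensional space of bigraded multiplications. The group $\mathcal G=\prod GL(A_{m,a}(X))$ acts on this space, and the stabilizer of $\bm$ is $H$.

We use the infinitesimal form of Luna's slice argument, as in \cite{DS}. By Corollary \ref{cor:reductive}, the subspace $S=(\operatorname{Lie}\mathcal G\cdot\bm)^\perp$ is $\mathfrak h$-invariant. By the implicit function theorem, elements of $\mathcal G$ close to $1$ move $\bm_i$ to points $\bm_i'\in\bm+S$ with $\bm_i'\to\bm$. Suppose $\zeta=\zeta_1+\zeta_2\in\mathfrak h\oplus\mathfrak h^\perp$ annihilates $\bm_i'$. Then $\zeta_2\bm_i'=-\zeta_1\bm_i'\in S$. The map $\zeta_2\mapsto\zeta_2\bm'$ modulo $S$ is injective for $\bm'=\bm$, hence also for $\bm'=\bm_i'$ when $i$ is large. So $\zeta_2=0$.

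The connected group $G$ fixes $\bm_i$. It is therefore conjugated into $H$. This gives $\rho_N:G\to H$ with the required property in degrees at most $N$.

Conjugate each $\rho_N$ so that it maps a fixed maximal torus of $G$ into a fixed maximal torus of $H$. The restriction to this torus is determined by the weights on an eigenbasis of the generators, for which there are finitely many possibilities. One restriction occurs for infinitely many $N$. A corresponding $\rho_N$ has the required character in every degree.
\end{proof}

\section{Identification of the tangent flows}\label{sec:identify}

Let $\widehat G=G\times\C^*$, where the second factor records $m$. By Proposition \ref{prop:equivariant}, $A(X)$ is a normal domain which is isomorphic to $A$ as a $\widehat G$-module.

\subsection{Three multiplicity-free models}\label{sec:three}

We treat $X_{\rm cusp}$ together with two models needed in \S\ref{sec:TypeII}.

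For $n=3,4$, let $q(x)=\sum_{j=1}^nx_j^2$ and consider the smooth variety $\Bl_0\{q(x)=w^3\}$. The group is $G=SO(n,\C)\times\C^*$, where $\C^*$ has weights $3$ on $x$ and $2$ on $w$. This is $X_{\rm cusp}$ if $n=3$, and we call it $X_{4,0}$ if $n=4$. The exceptional divisor has discrepancy $n-2$. Let $\Omega$ be the residue form and $\mathcal H_j$ the harmonic polynomials of degree $j$. Then
\begin{equation}\label{eq:cusp}
A_m=\fm^{(n-2)m}\Omega^{-m}=\bigoplus_{j+l\geq(n-2)m}\mathcal H_j\,w^l\,\Omega^{-m}.
\end{equation}
Put $\lambda=w^{n-2}\Omega^{-1}\in A_1$ and $\ell=3$.

Next, let $z_1,z_2,z_3,e$ be Cox coordinates on $\Bl_0\C^3$, so that the map to $\C^3$ is $(z_1e,z_2e,z_3e)$. Let
\[
X_{4,1}=\{z_1y_2-z_2y_1=z_3^2e\,y_3\}\subset\Bl_0\C^3\times\PP^2 .
\]
It is smooth, $-K=\cO(1,2)$ is ample, and the general fiber over $\C^3$ is $\PP^1$. Put $x'=(z_1,z_2)/z_3$, $x''=(y_1,y_2)/y_3$ and $w=z_3e$. The equation becomes $q(x):=\det(x',x'')=w$, and we set $\ell=1$. The group $G=SL_2\times(\C^*)^2$ acts, with the torus scaling $x'$ and $x''$. The section $\lambda=z_3y_3^2\in A_1$ is the inverse of the standard volume form in the coordinates $x',x''$. The irreducible summands of $A_m$ have highest weight vectors
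\begin{equation}\label{eq:X41}
(x_1')^\alpha(x_1'')^\beta w^\epsilon\lambda^m,\qquad\epsilon\geq0,\quad0\leq\alpha\leq\epsilon+m,\quad0\leq\beta\leq2m,
\end{equation}
and dimension $\alpha+\beta+1$.

In all three cases, $A[w^{-1},\lambda^{-1}]=B_1$, where
\[
B_c=\C[x,w^{\pm1},\lambda^{\pm1}]/(q(x)-cw^\ell).
\]
The $\widehat G$-module $B_c$ is multiplicity free and independent of $c$. Let $A^\circ\subset B_0$ be the sum of the irreducible summands which occur in $A$.

\begin{Lemma}\label{lem:dichotomy}
For these three models, $A(X)$ is equivariantly isomorphic to $A$ or to $A^\circ$. In the second case $X$ is singular.
\end{Lemma}

\begin{proof}
Choose $w,\lambda\in A(X)$ spanning the corresponding one-dimensional summands. Then $A(X)[w^{-1},\lambda^{-1}]$ is isomorphic to $B_1$ as a module, so it contains a copy of the coordinates $x$. By multiplicity one, $q(x)=cw^\ell$ for some $c$. The resulting map from $B_c$ is injective, since the highest weight vectors of $B_c$ are monomials and the target is a domain. It is therefore an isomorphism, and it identifies $A(X)$ with the sum of the summands occurring in $A$. If $c\neq0$, rescale $x$. If $c=0$, then $X$ contains the singular open set $\{q(x)=0,\ w\neq0\}$.
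\end{proof}

\subsection{Standard models}

\begin{Proposition}\label{prop:identify}
Consider an admissible sequence on a standard model $X_0$. Then $X\cong X_0$. The field $Z$, the function $d$ and the value $\cN(0)$ depend only on $X_0$. Moreover, there are biholomorphisms $\Phi_i:X\to X_0$ such that the convergence is realized by the $\Phi_i$ in place of the $\psi_i$.
\end{Proposition}

\begin{proof}
We first show that $A(X)\cong A$ equivariantly.

\emph{Toric models.} The domain $A(X)$ is graded by the same semigroup as $A$, with one-dimensional pieces. The nonzero homogeneous fractions form an extension of a lattice by $\C^*$. This extension splits, so $A(X)$ is the semigroup ring $A$.

\emph{The model $X_{\rm dl}$.} Here $A=\C[s,t,x,y,z]/(x^2+sy^2+tz^2)$, and the weights of $x,y,z$ form a basis of the character lattice of $\widehat G$. Choose nonzero elements of $A(X)$ with the weights of the five generators, and give them the same names. The elements $x^2$, $sy^2$, $tz^2$ lie in a two-dimensional weight space, so they satisfy a linear relation.

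Suppose two of them were proportional. Then one of $s$, $t$, $st$ would be a square in the fraction field, hence in $A(X)$ by normality. But half of its weight does not occur in $A_0=\C[s,t]$. So all three coefficients are nonzero, and rescaling gives an equivariant map $A\to A(X)$. Every weight vector of $A$ is a monomial times a binary form in $sy^2$ and $tz^2$. The map is therefore injective, and it is bijective by comparing dimensions.

\emph{The model $X_{\rm cusp}$.} We must exclude $A^\circ$. In that case $X=\Bl_0(\{q=0\}\times\C_w)$, and its anticanonical ring is again given by \eqref{eq:cusp}. Let $a$ and $b$ be the $Z$-weights of $x$ and $w$. In $A$ we have $w^3=q(x)$, so $d(w^3)\geq2d(x)$. By Proposition \ref{prop:equivariant} this says $3b\geq2a$. The section $w\Omega^{-1}$ has weight $-a$, so $a\leq3$ by Lemma \ref{lem:growth}. Hence $a-b\leq1$.

By Corollary \ref{cor:reductive}, we may assume that the compact torus scaling $x$ and $w$ separately acts isometrically. The form $\Omega$ has weight $(1,1)$ for this torus. By Proposition \ref{prop:DH}, the measure $re^{-ar-br'}dr\,dr'$ on $\{r,r'\geq0,\ r+r'\geq1\}$ has barycenter $(1,1)$. Let $I$ be its mass, and put $I_j=\int_0^1r^je^{-ar-b(1-r)}dr$. Integrating $\partial_r(r^2e^{-ar-br'})$ and $\partial_{r'}(rr'e^{-ar-br'})$ over the region gives
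\[
(a-2)I=I_2,\qquad(b-1)I=I_1-I_2 .
\]
The ratio $I_2/I_1$ is decreasing in $a-b$. So $I_2/I_1\geq\frac{2e-5}{e-2}>\frac35$. Therefore
\[
2a-3b=1+\frac{5I_2-3I_1}{I}>0,
\]
a contradiction.

Thus $X\cong X_0$ in all cases. The derivation $L_Z$ commutes with $\widehat G$. From the presentations above, $Z$ lies in the Lie algebra of the center of $G$. By Corollaries \ref{cor:reductive} and \ref{cor:countable}, $Z$ and $W=\cN(0)$ depend only on $X_0$. Each isotypic component of $A_m$ has a single $Z$-weight. By Proposition \ref{prop:equivariant}, $d$ is then the filtration by $Z$-weights.

We may now take $U_{m,a}$ to be the weight spaces of $Z$ in $A$, so that $\gr A=A$. In a large truncation, $\bm_i$ lies in the $\mathcal G$-orbit of $\bm$. Orbits of algebraic groups are locally closed, so $\bm_i=k_i\bm$ with $k_i\to1$ in $\mathcal G$. After correcting $\iota_i$ by $k_i$, it extends to an algebra isomorphism $A(X)\to A$. Let $\Phi_i:X\to X_0$ be the induced biholomorphism. Since $\psi_i^*\iota_i\sigma\to\sigma$ for the generators, $\Phi_i^{-1}\circ\psi_i\to\mathrm{id}$ locally smoothly.
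\end{proof}

\section{Contractions of threefolds}\label{sec:threefolds}

Let $\mathbb L=\Bl_0\C^2$, with exceptional curve $E$. Two-dimensional fibers of contractions of smooth varieties are classified in \cite{AW}. We need the germs themselves, and we derive them by the method of Mori and Mukai \cite{MM}.

\begin{Proposition}\label{prop:threefolds}
If $n=3$ and $\dim Y\geq2$, then every germ of $\pi$ is one of the following standard models.
\begin{enumerate}[(i)]
\item If $\dim Y=3$: $\C^3$; $\C\times\mathbb L$; its blowup along $\{0\}\times E$; $\cO_{\PP^2}(-1)$; its blowup along a line in the zero section; $\cO_{\PP^2}(-2)$; $\cO_{\PP^1\times\PP^1}(-1,-1)$; $X_{\rm cusp}$.
\item If $\dim Y=2$: $\C^2\times\PP^1$; $\C\times\Bl_{\rm pt}(\C\times\PP^1)$; $X_{\rm dl}$; $\PP^1\times\mathbb L$; its blowup along $\{{\rm pt}\}\times E$.
\end{enumerate}
\end{Proposition}

\begin{proof}
We work near a fiber $F$, and use induction on the number of surfaces in $F$.

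Suppose $\dim F=1$. Then $Y$ is smooth, and $\pi$ is the blowup of a smooth curve or a conic bundle \cite{AW}. If the central conic has rank three or two, diagonalizing and using smoothness of $M$ gives the first two models in (ii). In rank one, the equation is $x^2+sQ_1+tQ_2=0$, where $Q_1,Q_2$ are quadratic forms in $y,z$ depending holomorphically on $(s,t)$. Smoothness of $M$ means that they have no common zero. Their pencil is then spanned by the squares of two independent linear forms, which vary holomorphically. This gives $X_{\rm dl}$.

Now let $S\subset F$ be an irreducible surface. A general relatively ample surface is generically finite over its image, and its intersection with $S$ is contracted. So $S$ is negative on some curve in $F$. The cone and contraction theorems hold near $F$ \cite{Nak}, so there is an extremal contraction $M\to M'$ whose ray is negative on $S$. By Mori's classification \cite{Mori} (see \cite{AW} for the analytic setting), either $M'$ is smooth and we blow up a point or a smooth compact curve $C$, or $S$ is contracted to a point with germ $\cO_{\PP^2}(-2)$, $\cO_{\PP^1\times\PP^1}(-1,-1)$ or $X_{\rm cusp}$.

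Consider the blowup of a curve $C$. If $C$ is rational with normal bundle $\cO(a)\oplus\cO(b)$, $a\geq b$, then the minimal section of $S\to C$ has anticanonical degree $b+2$. So $b\geq-1$. If $-K_{M'}$ is not ample over $Y$, then $-K_{M'}\cdot C\leq0$. Since
\[
0<K_M^2\cdot S=-K_{M'}\cdot C+2-2g(C),
\]
the curve $C$ is then rational with $a=b=-1$. So $S=\PP^1\times\PP^1$ with normal bundle $\cO(-1,-1)$. Call $S$ \emph{rigid} in this case, and in the three cases where $M'$ is singular.

Suppose some $S$ is not rigid. Then $M'$ is smooth and $-K_{M'}$ is ample over $Y$, so $M'$ is in the list by induction. In the list, every point of a nontrivial fiber lies on a curve of anticanonical degree at most two. So a point can be blown up only in $\C^3$. A curve $C$ which is blown up cannot meet another curve of anticanonical degree one. Inspection of the list leaves the following possibilities: the fiber of $\C\times\mathbb L$, of $\C^2\times\PP^1$ or of $X_{\rm dl}$; a curve $\{{\rm pt}\}\times E$ in $\PP^1\times\mathbb L$; and a curve in the zero section of $\cO_{\PP^2}(-1)$. The reduced fiber of $X_{\rm dl}$ has normal bundle $\cO(1)\oplus\cO(-2)$, so it is excluded. A plane curve must be a line, since lines have anticanonical degree two. The resulting blowups are all in the list.

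Finally, suppose every surface in $F$ is rigid. Then $-S|_S$ is ample, and every effective Cartier divisor on $S$ is nef. So these surfaces are pairwise disjoint. If $F\neq S$, then some extremal ray is positive on $S$, and its contraction is finite on $S$. It is not of fiber type, for its target would be a noncompact irreducible surface containing a compact one. So it is divisorial. The contracted curves meeting $S$ then sweep out another surface in $F$ which meets $S$, a contradiction. Hence $F=S$. The germ is then in the list, by Mori's description or, for $\PP^1\times\PP^1$, by Grauert's theorem on neighborhoods of exceptional divisors \cite{Gr}.
\end{proof}

\section{Type II singularities}\label{sec:TypeII}

Let $\pi:M\to Y$ be a nontrivial contraction of a projective manifold with $-K_M$ relatively ample. For sufficiently ample $D$, the class $2\pi c_1(\pi^*D-K_M)$ is K\"ahler, and every flow starting in it has contraction $\pi$. If \eqref{eq:TypeI} holds, then all tangent flows are smooth. So it suffices to exhibit germs with singular tangent flows.

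\subsection{Pencils of cubic surfaces}

\begin{Proposition}\label{prop:cubic}
Let $\pi:M\to\PP^1$ be a Lefschetz pencil of cubic surfaces. Every tangent flow at a point of a nodal fiber is singular.
\end{Proposition}

\begin{proof}
Let $z$ be a coordinate on the base vanishing at the nodal fiber. By Lemmas \ref{lem:limits} and \ref{lem:positive}, $z/c_i$ subconverges to a nonconstant homogeneous function $h$, for some $c_i\to0$. Then $d(z^j)=jd(z)$. Proposition \ref{prop:graded} gives $A_0(X)=\C[h]$, so $h$ is proper.

If $X$ is smooth, then $h^{-1}(1)$ is a smooth del Pezzo surface, and the fibers $\{z=c_i\}$ converge smoothly to it. So it is a smooth cubic, and these fibers converge to it in the GIT moduli space of cubic surfaces. They also converge to the nodal cubic, which is GIT stable. This is a contradiction.
\end{proof}

\subsection{Two fourfold germs}

\begin{Lemma}\label{lem:su2}
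Suppose $SU(2)$ acts nontrivially on a limit shrinker by holomorphic isometries preserving $f$. Let $u_1,u_2,u_3$ be the potentials of the Pauli matrices. Then $\int|u_3|\,d\nu\geq1$.
\end{Lemma}

\begin{proof}
We have $\Delta_fu_j=-u_j$. The commutation relations give $|\operatorname{Im}\langle\partial u_1,\partial u_2\rangle|=|u_3|$. Let $\mathbf u=(u_1,u_2,u_3)$ and $\rho=(|\mathbf u|^2+\epsilon)^{1/2}$. At a given point, rotate so that $\mathbf u=(0,0,|\mathbf u|)$. Then
\[
\rho\,\Delta_f\rho\geq-|\mathbf u|^2+|\partial u_1|^2+|\partial u_2|^2\geq-|\mathbf u|^2+2|\mathbf u| .
\]
Divide by $\rho$, integrate, and let $\epsilon\to0$. This gives $\int|\mathbf u|\,d\nu\geq2$. By rotational symmetry, $\int|u_3|\,d\nu=\frac12\int|\mathbf u|\,d\nu$.
\end{proof}

\begin{Proposition}\label{prop:unstable}
If the germ of $\pi$ at $y$ is $X_{4,0}$ or $X_{4,1}$, then every tangent flow over $y$ is singular.
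\end{Proposition}

\begin{proof}
Otherwise $A(X)\cong A$ equivariantly, by Lemma \ref{lem:dichotomy}. Then $Z$ is central in $\operatorname{Lie}G$, and we may assume that a maximal compact subgroup of $G$ acts isometrically. The weights of $u_3$ on a representation of highest weight $j$ are $-j,-j+2,\dots,j$. So by Proposition \ref{prop:DH} and Lemma \ref{lem:su2}, the rescaled highest weight $j/m$ has mean at least $2$ in the limit. We write $\E$ for means with respect to the limiting distribution weighted by $e^{-f}$.

\emph{The germ $X_{4,0}$.} For one $SU(2)$ factor of $\operatorname{Spin}(4)$, $\mathcal H_j$ consists of $j+1$ copies of the representation of highest weight $j$. The form $\Omega$ has central weight $8$. By \eqref{eq:cusp}, the distribution of $(r,r')=(j,l)/m$ has density proportional to $r^2e^{-c(3r+2r')}$ on $\{r,r'\geq0,\ r+r'\geq2\}$. It satisfies $\E[3r+2r']=8$ and $\E r\geq2$. On the segment $3r+2r'=\varrho$, the variable $r$ ranges over $[0,\min(\varrho/3,\varrho-4)]$ with density proportional to $r^2$. Its mean there is at most $\varrho/4$, with strict inequality for $\varrho<6$. So $\E r<2$, a contradiction.

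\emph{The germ $X_{4,1}$.} Let $a,b$ be the $Z$-weights of $x',x''$, and let $c=a+b>0$ be that of $w$. By \eqref{eq:X41}, the density is proportional to
\[
(\alpha+\beta)e^{-a\alpha-b\beta-c\epsilon}\qquad\text{on}\quad\{\epsilon\geq0,\ 0\leq\alpha\leq\epsilon+1,\ 0\leq\beta\leq2\}.
\]
Since $\lambda$ has weight $(-2,-2)$, we have $\E[\alpha+\epsilon]=\E[\beta+\epsilon]=2$. Also $\E[\alpha+\beta]\geq2$. Hence
\begin{equation}\label{eq:means}
\E\alpha=\E\beta\geq1,\qquad\E\epsilon=\E(\alpha-1)_++c^{-1}\leq1 .
\end{equation}
Let $\bar\alpha,\bar\beta$ be the means for the density with the factor $\alpha+\beta$ omitted. The true marginal densities of $\alpha$ and $\beta$ are proportional to
\[
(\alpha+\bar\beta)e^{-a\alpha-c(\alpha-1)_+}\qquad\text{and}\qquad(\beta+\bar\alpha)e^{-b\beta}.
\]
A log-concave density on $[0,\infty)$ has second moment at most twice the square of its mean. So $\E\alpha\leq2\bar\alpha$, and $\bar\alpha\geq\frac12$. Now $\E\beta$ is decreasing in $\bar\alpha$ and in $b$, and
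\[
\int_0^2(\beta-1)(\beta+\tfrac12)e^{-3\beta/4}\,d\beta=\tfrac1{27}\big(86-386e^{-3/2}\big)<0 .
\]
Hence $b<\frac34$. It follows that $\bar\beta\geq1-(\coth\frac34-\frac43)\geq\frac34$.

Let $\rho$ be the density of $\alpha$. Let $\rho_*$ be the probability density of the same form with $(\bar\beta,a,c)=(\frac34,\frac7{12},\frac43)$. Direct integration gives
\[
\E_*\alpha=0.991\ldots<1,\qquad\E_*(\alpha-1)_+=0.269\ldots>\tfrac14 .
\]
If $c\geq\frac43$, then $a>\frac7{12}$ and $\rho/\rho_*$ is decreasing. This gives $\E\alpha<1$, contrary to \eqref{eq:means}.

So $c<\frac43$. Then $\log(\rho/\rho_*)$ is convex, and $\{\rho<\rho_*\}$ is an interval. Choose a nondecreasing affine function $l$ which is at least $(\alpha-1)_+$ on this interval and at most $(\alpha-1)_+$ off it. Then
\[
\E(\alpha-1)_+-\E_*(\alpha-1)_+\geq\E\,l-\E_*l\geq0 .
\]
Thus $\E\epsilon>\frac14+\frac34=1$, which again contradicts \eqref{eq:means}.
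\end{proof}

\section{Proofs of Theorems \ref{thm:range} and \ref{thm:local}}\label{sec:proofs}

The \emph{rank} of a standard germ is the least $r$ such that it is the germ of $X_0=X_0'\times\C^{n-r}$, with $X_0'$ a standard model of dimension $r$. Let $F'$ be the central fiber of $X_0'$, and put $S=F'\times\C^{n-r}$.

At a fiber outside $S$, the germ of $X_0$ is toric and has rank less than $r$. For toric $X_0'$ this follows from the orbit decomposition of its base. For $X_{\rm dl}$ and $X_{\rm cusp}$ it follows from the equations. So $S$ is the locus of rank $r$, and it is preserved by all automorphisms of $X_0$.

\begin{proof}[Proof of Theorem \ref{thm:local}]
Part (ii) is Proposition \ref{prop:identify} for a constant sequence, except for the curvature bound, which will follow from (i). The base points stay in a compact set by Proposition \ref{prop:basic}(iv).

To prove (i), call a sequence of rescalings $\cM_i$ of our flow, based at points $p_i$, \emph{bad of rank $r$} if the following hold.
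\begin{enumerate}[(a)]
\item The $\cM_i$ converge smoothly to a flow $\cM_\infty$, which is either the flow on $M$ or that of a smooth limit shrinker. The points $p_i$ converge to a point of a fiber $F$ at which the germ is standard of rank $r$.
\item The convergence maps are holomorphic on a neighborhood $\cV$ of $F$, and the Ricci potentials $v$ of the $\cM_i$ are defined on their images.
\item $|\Rm_{g_{i,\sigma_i}}|(p_i)\to\infty$ for some $\sigma_i\in(0,1]$.
\end{enumerate}
If (i) fails, then a bad sequence exists, with $\cM_\infty$ the flow on $M$. Choose a bad sequence of least rank $r$. Identify $\cV$ with an open subset of $X_0=X_0'\times\C^{n-r}$.

Let $D_i(\tau)$ be the $g_{i,\tau}$-distance from $p_i$ to $S\cap\cV$. Then $D_i\to0$ locally uniformly on $(0,1]$, and $\sigma_i\to0$. Let $\tau_i$ be the least number in $[\sigma_i,1]$ such that $D_i\leq1$ on $[\tau_i,1]$. Then $\tau_i\to0$, and either $\tau_i=\sigma_i$ or $D_i(\tau_i)=1$.

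Choose $q_i\in S\cap\cV$ within $g_{i,\tau_i}$-distance $2$ of $p_i$. By Proposition \ref{prop:basic}(iii) and Lemma \ref{lem:positive}, the points $q_i$ approach $F$. After shrinking $\cV$ and translating slightly in $\C^{n-r}$, we may assume $q_i\in F$.

Base the flows at $q_i$. A subsequence converges to $\cM_\infty$, based at a point of $F$. For large $i$ all these flows, as well as their limit, are marked by $\cV$. Apply Proposition \ref{prop:identify} to each of them as a constant sequence. It shows that they all have the same $d$ and the same $\cN(0)$. So, together with the scales $\tau_i$, they form an admissible sequence.

Now apply Proposition \ref{prop:identify} to this sequence. The flows $g_{i,\tau\tau_i}$ subconverge to a smooth shrinker $X$, by means of biholomorphisms $\Phi_i:X\to X_0$. We may assume $\Phi_i^{-1}(p_i)\to p'\in X$. Since the convergence is smooth, (c) forces $\sigma_i/\tau_i\to0$. In particular, $D_i(\tau_i)=1$.

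The set $\Phi_i^{-1}(S)$ is the locus of rank $r$ in $X$, so it does not depend on $i$. The point $p'$ is at distance $1$ from it. Hence the germ of $X$ at the fiber through $p'$ has rank less than $r$. The flows $g_{i,\tau\tau_i}$, based at $p_i$, therefore form a bad sequence of smaller rank. This contradiction proves (i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:range}]
In (i), the hypothesis says that $\dim Y\geq2$. The conclusion follows from Proposition \ref{prop:threefolds}, Theorem \ref{thm:local} and the compactness of $Y$.

For (ii), the product of a Type II flow with a flat elliptic curve changes $(n,k)$ to $(n+1,k)$. The product with a round $\PP^1$ which disappears at time $T$ changes it to $(n+1,k+1)$. So four cases suffice. The case $(3,3)$ is \cite{MT}, and $(3,2)$ is Proposition \ref{prop:cubic}.

For $(4,0)$, let $Y$ be a projective closure of $\{q(x)=w^3\}\subset\C^5$ with its singularities at infinity resolved, and let $M=\Bl_0Y$.

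For $(4,1)$, let $Y=\PP^3\supset\C^3$. Over $\Bl_0\PP^3$, take the bundle of lines in $\cO\oplus\cO\oplus\cO_{\PP^3}(-1)$. Let $M$ be the hypersurface in it given by the equation of $X_{4,1}$. The coefficients $z_1$, $z_2$, $z_3^2e$ have no common zero away from the exceptional divisor. So $M$ is a $\PP^1$-bundle over $\PP^3\setminus\{0\}$.

In both cases $M$ is smooth, $-K_M$ is ample over $Y$, and Proposition \ref{prop:unstable} applies.
\end{proof}

\end{document}
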